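\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D_\kappa}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ {\it #1.}\ }

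\begin{document}

\title[Sharp Besov range for the inhomogeneous Navier-Stokes system]{The sharp Besov range for small solutions of the 3-D inhomogeneous incompressible Navier-Stokes system with bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3-D inhomogeneous incompressible Navier-Stokes system with an initial density which is only assumed to lie between two arbitrary positive constants. We prove global existence and uniqueness for initial velocities that are small in $\dot B^{-1+3/p}_{p,\infty}$, for all $p\le p_*=12/(6-\sqrt2)=2.616\ldots$ The range known before was $p\le2$. The exponent $p_*$ is optimal: for each $p>p_*$ and a large enough fixed density ratio, there are smooth solutions whose velocity is arbitrarily small in $\dot B^{-1+3/p}_{p,1}$ initially and becomes arbitrarily large in $\dot B^{-1}_{\infty,\infty}$. In particular, the estimates of Kato's $L^3$ theorem fail for general bounded densities. For densities close to a constant we obtain uniqueness for every $p<\infty$.
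\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with small solutions, in critical spaces, of the inhomogeneous incompressible Navier-Stokes system
\begin{equation}\label{INS}
\left\{\begin{array}{l}
\p_t\rho+u\cdot\na\rho=0,\qquad (t,x)\in\R^+\times\R^3,\\
\rho(\p_tu+u\cdot\na u)-\D u+\na\pi=0,\\
\dive u=0,\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $\pi$. We assume no regularity of $\rho_0$ and no smallness of its oscillation, as is natural for a mixture of immiscible fluids.

The lower and upper bounds of the density are preserved in time, and \eqref{INS} is invariant under the two transformations
\begin{equation}\label{scal}
(\rho,u)\mapsto(\rho,\ell u)(\ell^2t,\ell x)\quad\text{and}\quad(\rho,u)\mapsto(c\rho,c^{-1}u)(t/c,x),\qquad \ell,c>0.
\end{equation}
By the second one, a density lying between two positive constants may be assumed to belong to
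\[
\cD=\{\sigma\in L^\infty(\R^3):\ 1\le\sigma\le\kappa\},
\]
where $\kappa$ is the density ratio. The first one singles out the critical spaces for the velocity, such as $\dot H^{1/2}$, $L^3$, $BMO^{-1}$ and
\[
\cB_{p,r}=\dot B^{-1+3/p}_{p,r}(\R^3),
\]
which increase with $p$ and $r$. For constant density, small data generate global solutions in $\dot H^{1/2}$ (Fujita and Kato \cite{FK}), in $L^3$ (Kato \cite{Kato}), in $\cB_{p,\infty}$ for all $p<\infty$ (Cannone, Meyer and Planchon \cite{CMP}) and in $BMO^{-1}$ (Koch and Tataru \cite{KT}). Norm inflation occurs in $\cB_{\infty,\infty}$ (Bourgain and Pavlovi\'c \cite{BP}).

For weak solutions of \eqref{INS} with finite energy we refer to \cite{Lions}. The critical theory began with Danchin \cite{D03}, under a Besov regularity assumption on the density; see also Danchin and Mucha \cite{DM}. When $\rho_0$ is close to a constant in $L^\infty$, existence in $\cB_{p,r}$ with $p<3$ is due to Huang, Paicu and Zhang \cite{HPZ} and to Danchin and Wang \cite{DW}. Under the same assumption, Hao, Shao, Wei, P.~Zhang and Z.~Zhang \cite{HSWZZ} proved existence when $\rho_0u_0$ is small in $\cB_{p,\infty}$, $3<p<\infty$, and uniqueness when $p<6$. Recently Hu, Nguyen, Shao, Wei, P.~Zhang and Z.~Zhang \cite{HN} obtained global solutions for velocities in $L^2$ that are small in $BMO^{-1}$, with a nearly constant $C^2$ density.

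The first critical result for all densities in $\cD$, with $\kappa$ arbitrary, is the main theorem of P.~Zhang \cite{Z}: there is a global solution if $u_0$ is small in $\dot B^{1/2}_{2,1}$, the threshold depending only on $\kappa$. Its uniqueness was proved in \cite{DW}. The space was enlarged to $\dot H^{1/2}$ by Hao, Shao, Wei and Z.~Zhang \cite{HSWZ}. Abidi, Gui and P.~Zhang \cite{AGZ} required smallness only in $\dot B^{1/2}_{2,\infty}$, and all small data in $\dot B^{1/2}_{2,\infty}$ are covered in \cite{HSWZZ}. Vacuum is allowed in \cite{HSWZ,HSWZZ}. These proofs rest on energy estimates and, to our knowledge, none of the known results for general $\rho_0\in\cD$ goes beyond $p=2$. One may expect the whole range $p<\infty$ to be admissible. We show that the admissible range ends exactly at
\begin{equation}\label{pstar}
p_*=\frac{12}{6-\sqrt2}=2.616\ldots,\qquad\text{that is,}\qquad 3-\frac6{p_*}=\frac1{\sqrt2}.
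\end{equation}

We use the following notion of solution.

\begin{defi}
Let $\rho\in L^\infty(\R^+\times\R^3)$, and let $u\in L^2_{\rm loc}([0,\infty)\times\R^3)\cap C((0,\infty);L^2_{\rm loc})$ be divergence free. We call $(\rho,u)$ a global weak solution with initial density $\rho_0$ and initial momentum $m_0$ if
\begin{gather*}
\iint\rho(\p_t\phi+u\cdot\na\phi)\,dx\,dt+\int\rho_0\phi(0)\,dx=0,\\
\iint\bigl(\rho u\cdot(\p_t\Phi+u\cdot\na\Phi)+u\cdot\D\Phi\bigr)\,dx\,dt+\langle m_0,\Phi(0)\rangle=0
\end{gather*}
for all $\phi,\Phi\in C_c^\infty([0,\infty)\times\R^3)$ with $\dive\Phi=0$. For \eqref{INS} we take $m_0=\rho_0u_0$. We always use the representative of $\rho$ which is weak-$*$ continuous in time.
\end{defi}

Our estimates involve a weighted $L^2$ norm. For a parameter $\beta\in(0,3)$ we put
\begin{equation}\label{X}
\|f\|_{\cX}=\sup_{y\in\R^3}\Bigl(\int_{\R^3}\frac{|f(x)|^2}{|x-y|^\beta}\,dx\Bigr)^{1/2},\qquad s=\frac{1-\beta}2.
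\end{equation}

\begin{thm}\label{thm1}
For every $\kappa\ge1$ there exist $p_\kappa>p_*$, $\beta\in(1/\sqrt2,1)$ and positive constants $\e_0,\e_1,C$ with the following property. Let $1\le p\le p_\kappa$ and $\rho_0\in\cD$, and let $u_0$ be divergence free with $\|u_0\|_{\cB_{p,\infty}}\le\e_0$. Set $u_L=e^{t\D}u_0$. Then \eqref{INS} has a global weak solution with $\rho(t)\in\cD$ such that, for $t>0$,
\begin{gather}
\|u(t)\|_{\dot B^{-1}_{\infty,\infty}}+\sqrt t\,\|u(t)\|_{L^\infty}+t\|\na u(t)\|_{L^\infty}\le C\|u_0\|_{\cB_{p,\infty}},\label{est1}\\
\bigl\|t^{-s/2}\bigl(u-u_L,\ \sqrt t\,\na u,\ t\na^2u,\ tD_tu,\ t\na\pi\bigr)\bigr\|_{L^\infty(\R^+;\cX)}\le C\|u_0\|_{\cB_{p,\infty}},\label{est2}
\end{gather}
where $D_t=\p_t+u\cdot\na$. It is the only global weak solution satisfying
\begin{equation}\label{class}
\rho(t)\in\cD,\quad\sup_{t>0}\sqrt t\,\|u(t)\|_{L^\infty}\le\e_1,\quad\sup_{t>0}t^{-s/2}\|(u-u_L,\sqrt t\,\na u)(t)\|_{\cX}<\infty.
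\end{equation}
\end{thm}

\begin{rmk}
(1) We have the strict inclusions $\dot B^{1/2}_{2,1}\subset\dot H^{1/2}\subset\dot B^{1/2}_{2,\infty}\subset\cB_{p_*,\infty}$. Under the assumption of \cite{Z} on the density, the number of derivatives required of $u_0$ drops from $1/2$ to $(2-\sqrt2)/4=0.146\ldots$

(2) Unlike \cite{HSWZ,HSWZZ}, we need a positive lower bound for the density. For positive times the solution is measured in $\cX$, and we do not assert that the $\cB_{p,\infty}$ norm is propagated.
\end{rmk}

The next theorem shows that no larger exponent works for all density ratios.

\begin{thm}\label{thm2}
For every $p>p_*$ there exists $\kappa$ with the following property. For each $\delta>0$ there are $\rho_0\in\cD$ and a divergence free $u_0$, with
\[
\rho_0-1,\ u_0\in C_c^\infty(\R^3),\qquad\|u_0\|_{\cB_{p,1}}\le\delta,
\]
such that the smooth solution of \eqref{INS} exists on $[0,\delta]$ and satisfies
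\[
\|u(\delta)\|_{\dot B^{-1}_{\infty,\infty}}\ge\delta^{-1}\quad\text{and}\quad\sqrt\delta\,\|u(\delta)\|_{L^\infty}\ge\delta^{-1}.
\]
\end{thm}

\begin{rmk}
(1) Since $p_*<3$, both $u_0$ and $\rho_0u_0$ can be taken small in $L^3$, hence in $BMO^{-1}$. So the estimates of \cite{Kato,CMP,KT} have no analogue on $\cD$ when $\kappa$ is large.

(2) Theorem \ref{thm2} asserts norm inflation, and does not assert blow-up. We do not determine the best exponent for a given value of $\kappa$.
\end{rmk}

For nearly constant densities, the proof of Theorem \ref{thm1} applies to every finite $p$.

\begin{thm}\label{thm3}
Let $3<p<\infty$ and $3-6/p<\beta<3$. There exist $\kappa>1$ and $\e_0,\e_1>0$ such that, for $\rho_0\in\cD$ and divergence free $m_0$ with $\|m_0\|_{\cB_{p,\infty}}\le\e_0$, there is exactly one global weak solution with data $(\rho_0,m_0)$ which satisfies \eqref{class} with $u_L=0$.
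\end{thm}

Here existence is known from \cite{HSWZZ}. For small enough data the solutions of that paper satisfy \eqref{class} (see Section \ref{S5}), so Theorem \ref{thm3} removes the restriction $p<6$ from their uniqueness.

\medskip
We close the introduction with some notation. We write $a\ls b$ for $a\le Cb$, where $C$ may depend on $\kappa$ and on the exponents. The Leray projector is $\PP$, and $\QQ=I-\PP$. We set $\langle x\rangle=(1+|x|^2)^{1/2}$, $B_r=B(0,r)$, $H^\infty=\bigcap_kH^k$ and $\dive(a\otimes b)=\sum_j\p_j(a^jb)$. The products $a\cdot b$ and $\langle f,g\rangle=\int f\cdot g\,dx$ are bilinear, also for complex fields, and symmetry of operators refers to this pairing.

\section{Ideas of the proof and structure of the paper}\label{S2}

Both main theorems come from the resolvent problem
\begin{equation}\label{res}
\la\sigma u-\D u+\na\pi=f,\qquad\dive u=0,\qquad\sigma\in\cD.
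\end{equation}
Here is the heuristic picture. On scales much larger than $|\la|^{-1/2}$, the homogeneous system behaves like a Darcy law $u=-K\na\pi$, $\dive(K\na\pi)=0$. If $\sigma$ oscillates on the scale $|\la|^{-1/2}$, both inertia and viscosity contribute to $K$. For imaginary $\la$ their phases differ by $\pi/2$. The pressure then solves an elliptic equation with complex coefficients, which has no maximum principle. For coefficients in a sector of opening $\pi/2$, the energy of a solution in $B_r$ is $O(r^{\cos(\pi/4)})$, and this is optimal. This is the origin of the number $1/\sqrt2$ in \eqref{pstar}.

Let $\Sigma_\vartheta=\{\la\ne0:|\arg\la|\le\frac\pi2+\vartheta\}$, where $0<\vartheta\le\frac\pi4$. For $\la\in\Sigma_\vartheta$ and $f\in L^2$, the Lax-Milgram lemma gives a unique solution $u=R_\sigma(\la)f\in H^2$ of \eqref{res}. The operators $\la R_\sigma(\la)$ are symmetric and uniformly bounded on $L^2$. Given $\kappa$ and $\beta_1\in(0,3)$, we say that $(R_{\beta_1})$ holds if there is $\vartheta$ such that
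\[
|\la|\,\|R_\sigma(\la)f\|_{L^2(|x|^adx)}\le C_a\|f\|_{L^2(|x|^adx)}\qquad\text{for }|a|<\beta_1,\ \la\in\Sigma_\vartheta,\ \sigma\in\cD.
\]
As $\cD$ is translation invariant, the weight may then be centered at any point.

\begin{prop}\label{P1}
For every $\kappa$, $(R_{\beta_1})$ holds for some $\beta_1\in(1/\sqrt2,1)$.
\end{prop}

The proof combines the compactness method of Avellaneda and Lin \cite{AL} with Moser iteration for complex coefficients. The latter is based on the condition of Cialdea and Maz'ya \cite{CM}, called $p$-ellipticity by Carbonaro and Dragi\v cevi\'c \cite{CD}, and was developed by Dindo\v s and Pipher \cite{DP}.

We pass to \eqref{INS} by freezing the density at the final time. The Stokes semigroup with a rough time independent density was used earlier by Xu \cite{Xu}. We rely on the classical local theory (see \cite{D04,Kim}): if $\rho_0\in\cD$, $\dive u_0=0$ and $\rho_0-1,u_0\in H^\infty$, there is a unique maximal solution with $(\rho-1,u,\na\pi)\in C^\infty([0,T^*);H^\infty)$, and $T^*<\infty$ only if $\|\na u(t)\|_{L^2}$ is unbounded. We call it the smooth solution. We also use the scale invariant H\"older norm
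\begin{align*}
\|u\|_*=\sup_{T>0}\Bigl(&\sqrt T\|u(T)\|_{L^\infty}+T\|\na u(T)\|_{L^\infty}+T^{\frac76}\|\na u(T)\|_{\dot C^{1/3}}\\
&+T^{\frac76}\sum_{k=0,1}\ \sup_{T/2\le t<T}\frac{\|\na^k(u(t)-u(T))\|_{L^\infty}}{(T-t)^{2/3-k/2}}\Bigr).
\end{align*}

\begin{prop}\label{P2}
Assume $(R_{\beta_1})$, $2/3<\beta<\min(1,\beta_1)$ and $2\le p<6/(3-\beta)$. If $N=\|u_0\|_{\cB_{p,\infty}}$ is small enough, the smooth solution is global and satisfies \eqref{est1}, \eqref{est2} and $\|u\|_*\le CN$. The constants are uniform for $\rho_0\in\cD$.
\end{prop}

\begin{prop}\label{P3}
Assume $(R_{\beta_1})$ and $0<\beta<\beta_1$. There is $\e_1>0$ such that two global weak solutions $(\rho,u)$ and $(\tilde\rho,\tilde u)$, with the same data and with densities in $\cD$, coincide if
\[
\|u\|_*\le\e_1,\quad\sup_{t>0}\sqrt t\,\|\tilde u\|_{L^\infty}\le\e_1,\quad\sup_{t>0}t^{-s/2}\|(\tilde u-u,\sqrt t\,\na(\tilde u-u))\|_{\cX}<\infty.
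\]
\end{prop}

These three propositions are proved in Section \ref{S3}.

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\beta_1$ from Proposition \ref{P1}, then $\beta\in(1/\sqrt2,\beta_1)$ and $p_\kappa\in(p_*,6/(3-\beta))$. By embedding we may suppose $p=p_\kappa<3$. Choose $\rho_0^n\in\cD$ with $\rho_0^n-1\in C_c^\infty$ and $\rho_0^n\to\rho_0$ a.e., and set
\begin{equation}\label{app}
u_0^n=\PP\sum_{|j|\le n}(\D_{j-1}+\D_j+\D_{j+1})({\bf 1}_{B_{R_n}}\D_ju_0)\in H^\infty.
\end{equation}
Then $\|u_0^n\|_{\cB_{p,\infty}}\ls\|u_0\|_{\cB_{p,\infty}}$. If $R_n$ grows fast enough, $u_0^n-\sum_{|j|\le n}\D_ju_0\to0$ in $L^p$, so that $u_0^n\to u_0$ in $L^p+L^\infty$.

Proposition \ref{P2} gives global solutions $(\rho^n,u^n)$ with uniform bounds. Along a subsequence, $u^n\to u$ locally uniformly in $(0,\infty)\times\R^3$ and $\rho^n\to\rho$ weak-$*$. By \eqref{est2}, $u^n$ is bounded in $L^\infty(0,1;L^2_{\rm loc})$, so we can pass to the limit in the weak formulation up to $t=0$. The bounds persist by lower semicontinuity. If $C\e_0\le\e_1$, the limit satisfies \eqref{class}, and Proposition \ref{P3} gives uniqueness.
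\end{proof}

For Theorem \ref{thm2}, we show that a fluid at rest can be linearly unstable in $L^p$ when $p>p_*$. The growing modes have infinite energy, so this is consistent with the energy law.

\begin{prop}\label{P4}
Let $p_*<p<3$. There exist $\kappa$, $C$, a number $\la$ with $\re\la>0$ and a real field $\psi\in C_c^\infty$ with the following property. For each $L\ge1$ there are a smooth $\rho_L\in\cD$ with $\|\na\rho_L\|_{L^\infty}\le C$ and a complex divergence free field $U_L\in W^{3,p}$ such that $\PP(\la\rho_LU_L-\D U_L)=0$ and
\[
\|U_L\|_{W^{2,4}}\le CL^{3/4},\qquad\Bigl|L^{-3}\int U_L(x)\cdot\psi(x/L)\,dx-1\Bigr|\le\frac CL.
\]
\end{prop}

\begin{prop}\label{P5}
In the setting of Proposition \ref{P4}, there is $\eta>0$ such that, for all large $L$ and all $T\ge1$, there is a smooth solution on $[0,T]$ with $\rho_0\in\cD$, $\rho_0-1,u_0\in C_c^\infty$ and
\[
\|u_0\|_{W^{1,p}}\le C_Le^{-T\re\la},\qquad L^{-3}\int u(T,x)\cdot\psi(x/L)\,dx\ge\frac\eta2L^{-3/4}.
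\]
\end{prop}

These two propositions are proved in Section \ref{S4}.

\begin{proof}[Proof of Theorem \ref{thm2}]
By embedding we may suppose $p<3$, so that $W^{1,p}\subset\cB_{p,1}$. Since $\psi\in L^1\cap\dot B^1_{1,1}$, the solution of Proposition \ref{P5} satisfies
\[
\|u(T)\|_{\dot B^{-1}_{\infty,\infty}}\ge c\eta L^{1/4},\qquad\sqrt T\|u(T)\|_{L^\infty}\ge c\eta L^{-3/4}\sqrt T.
\]
Choose first $L$ and then $T$ large. Finally use the first transformation in \eqref{scal} to send $T$ to $\delta$.
\end{proof}

Theorem \ref{thm3} is proved in Section \ref{S5}. Appendix \ref{SA} contains the facts on weighted spaces that we use.

\section{The proof of Theorem \ref{thm1}}\label{S3}

We start with a decay estimate for the homogeneous resolvent system.

\begin{lem}\label{decay}
There exist $\beta_1\in(1/\sqrt2,1)$, $r_0\in(0,1/8)$ and $\vartheta,\bar\e>0$, depending only on $\kappa$, with the following property. If $\sigma\in\cD$, $\la\in\Sigma_\vartheta$, $|\la|=1$, $0<\e\le\bar\e$, and $(u,\pi)\in H^2(B_1)\times H^1(B_1)$ solves
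\begin{equation}\label{eps}
\la\sigma u-\e^2\D u+\na\pi=0,\qquad\dive u=0\quad\text{in }B_1,
\end{equation}
then $\int_{B_{r_0}}|u|^2\le r_0^{\beta_1}\int_{B_1}|u|^2$.
\end{lem}

\begin{proof}
Consider any sequence of solutions with $\sigma_n\in\cD$, $\e_n\to0$, $\la_n\to\la=e^{i\phi}$, $|\phi|\le\pi/2$, and $\|u_n\|_{L^2(B_1)}=1$. We shall find $b\in(1/\sqrt2,1)$ and $C_1$, depending only on $\kappa$, such that along a subsequence
\begin{equation}\label{goal}
\limsup_{n\to\infty}\int_{B_r}|u_n|^2\le C_1r^b\qquad\text{for }r<1/8.
\end{equation}
The lemma then follows by contradiction, once we fix $\beta_1\in(1/\sqrt2,b)$ and $r_0$ with $C_1r_0^b<r_0^{\beta_1}$. By conjugation we may assume $\phi\ge0$.

\step{Passage to the limit} A solution of \eqref{eps} satisfies $\D^2u=-\e^{-2}\la\curl\curl(\sigma u)$. Interior regularity for $\D^2$ gives
\begin{equation}\label{int}
\|u\|_{H^2(B_r)}\le C_r(1+\e^{-2})\|u\|_{L^2(B_1)}\qquad(r<1,\ \e>0).
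\end{equation}
Hence $v_n=-\e_n^2\D u_n$, $\e_n\na u_n$ and $\na\pi_n$ are bounded in $L^2_{\rm loc}(B_1)$, and $v_n\rightharpoonup0$. Normalize $\pi_n$ to have mean zero on $B_{1/2}$. Along a subsequence, $u_n\rightharpoonup u$ in $L^2$, and $\pi_n\to\pi$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. We may also assume that, as measures,
\[
\sigma_n|u_n|^2\rightharpoonup\mu,\quad\e_n^2|\na u_n|^2\rightharpoonup\nu,\quad\sigma_nu_n\cdot u_n\rightharpoonup\mu',\quad\e_n^2\na u_n:\na u_n\rightharpoonup\nu',
\]
where $|\mu'|\le\mu$ and $|\nu'|\le\nu$. Since $u_n$ and $v_n$ are divergence free, integration by parts shows that
\[
\na\pi_n\cdot\bar u_n\rightharpoonup\na\pi\cdot\bar u,\qquad\na\pi_n\cdot u_n\rightharpoonup\na\pi\cdot u,\qquad\na\pi_n\cdot\bar v_n\rightharpoonup0.
\]
Likewise $v_n\cdot\bar u_n\rightharpoonup\nu$ and $v_n\cdot u_n\rightharpoonup\nu'$. Multiplying \eqref{eps} by $\bar u_n$ and by $u_n$, we obtain
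\[
E:=-\na\pi\cdot\bar u=\la\mu+\nu,\qquad E':=-\na\pi\cdot u=\la\mu'+\nu'.
\]
As $\re(e^{-i\phi/2}E)=\cos(\phi/2)(\mu+\nu)$, the four measures are absolutely continuous. We identify them with their densities.

The weak limit of $|v_n|^2+|\na\pi_n|^2$ equals that of $|v_n+\na\pi_n|^2=\sigma_n^2|u_n|^2$, so it is at most $\kappa\mu$. With the Cauchy-Schwarz inequality this gives, almost everywhere,
\begin{equation}\label{pt}
|u|^2\le\mu,\qquad|\na\pi|^2\le\kappa\mu,\qquad\nu\le\sqrt\kappa\,\mu.
\end{equation}
In the same way, considering $\na\pi_n\cdot(u_n-\zeta\bar u_n)$ with $|\zeta|=1$, we find $|E'-\zeta E|^2\le2\kappa\mu(\mu-\re(\bar\zeta\mu'))$. We use this for a countable dense set of $\zeta$ and conclude that
\begin{equation}\label{Ep}
|E'|\le\min\Bigl(|\mu'|+\nu,\ |E|+\sqrt{2\kappa\mu(\mu-|\mu'|)}\Bigr).
\end{equation}

\step{An algebraic inequality} We claim that there are $b\in(1/\sqrt2,1)$ and $c,t>0$, depending only on $\kappa$, such that
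\begin{equation}\label{alg}
\re\bigl(e^{-i(\phi/2+t)}E\bigr)\ge b|E'|+c\mu\qquad\text{a.e.}
\end{equation}
Both sides vanish where $\mu=0$, and elsewhere we may normalize $\mu=1$. By \eqref{pt} and \eqref{Ep}, the quadruple $(\phi,\nu,|\mu'|,|E'|)$ then lies in a compact set depending only on $\kappa$. On this set consider
\[
F_t=\cos(\phi/2-t)+\nu\cos(\phi/2+t)-|E'|/\sqrt2.
\]
The first bound in \eqref{Ep} gives $F_0\ge0$, with equality only if $\phi=\pi/2$, $|\mu'|=1$ and $|E'|=1+\nu$. In that case the second bound reads $1+\nu\le\sqrt{1+\nu^2}$, so $\nu=0$. At this point $\p_tF_t|_{t=0}=\sin(\pi/4)>0$. By compactness, $\min F_t>0$ for some small $t>0$. Since $|E'|$ is bounded, \eqref{alg} follows.

\step{Moser iteration} Let $2\le k\le k_*:=2/(1-b)$ and $\pi_M=\min(|\pi|,M)$. The function $-\bar u\cdot\na(\pi\pi_M^{k-2})$ equals $M^{k-2}E$ where $|\pi|\ge M$. Elsewhere it equals
\[
\frac k2|\pi|^{k-2}\Bigl(E+\Bigl(1-\frac2k\Bigr)\frac{\pi}{\bar\pi}\,\overline{E'}\Bigr).
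\]
We test $\dive\bar u=0$ with $\chi^2\pi\pi_M^{k-2}$, where $\chi\in C_c^\infty(B_1)$ is real. Since $1-2/k\le b$, \eqref{alg} gives
\[
c\int\chi^2\pi_M^{k-2}\mu\le2\int|\chi||\na\chi||u||\pi|\pi_M^{k-2}.
\]
Using \eqref{pt} and letting $M\to\infty$, we get
\begin{equation}\label{cacc}
\int\chi^2|\pi|^{k-2}(\mu+|\na\pi|^2)\le C\int|\na\chi|^2|\pi|^k.
\end{equation}
By Sobolev's inequality, a local $L^k$ bound for $\pi$ implies a local $L^{3k}$ bound. Also $\|\pi\|_{L^2(B_{1/2})}\le C$, because $\int_{B_1}\mu\le\kappa$. After finitely many steps, $\|\pi\|_{L^{3k_*}(B_{1/4})}\le C$. Now \eqref{cacc} with $k=2$ and H\"older's inequality give
\[
\int_{B_r}\mu\le Cr^{-2}\int_{B_{2r}}|\pi|^2\le C_1r^{1-2/k_*}=C_1r^b.
\]
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
By scaling we may take $|\la|=1$. Let $u=R_\sigma(\la)f$ with $f=0$ in $B_R$. For $R'\le R$, the field $u(R'\cdot)$ solves a system \eqref{eps} with $\e=1/R'$. We apply Lemma \ref{decay} to the radii $R'=R,r_0R,r_0^2R,\dots$ as long as $R'\ge1/\bar\e$. For $R'<1/\bar\e$, \eqref{int} gives $\|u\|_{L^\infty(B_{R'/2})}^2\ls R'^{-3}\int_{B_{R'}}|u|^2$. Together these yield
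\[
\int_{B_r}|u|^2\ls(r/R)^{\beta_1}\|f\|_{L^2}^2\qquad\text{for all }0<r<R.
\]
The conclusion follows from Lemma \ref{schur}.
\end{proof}

In the rest of this section we assume $(R_{\beta_1})$ and $0<\beta<\beta_1<3$. In particular $s>-1$. Let $P_\sigma$ be the orthogonal projection of $L^2(\sigma dx)$ onto the divergence free fields, and let $A_\sigma$ be the self-adjoint operator on its range associated with the form $\int|\na u|^2$. Define
\[
G(t)f=G_\sigma(t)f=e^{-tA_\sigma}P_\sigma(f/\sigma)=\frac1{2\pi i}\int_{\Gamma_t}e^{\la t}R_\sigma(\la)f\,d\la,
\]
where $\Gamma_t$ is the boundary of $\{\la\in\Sigma_\vartheta:|\la|\ge1/t\}$. The operator $G(t)$ is symmetric and annihilates gradients, and $G(t+t')=G(t)\sigma G(t')$. The fields $\sigma G'(t)f-\D G(t)f$ and $\sigma G(0)f-f$ are gradients.

Since $-\D R_\sigma(\la)f=\PP(f-\la\sigma R_\sigma(\la)f)$, the operators $|\la|^{1-k/2}\na^kR_\sigma(\la)$, $k\le2$, are uniformly bounded on $L^2(|x-y|^adx)$ for $|a|<\beta_1$. The contour integral, the symmetry and the semigroup law then show that $\na^k\p_t^jG(t)\na^l$ has norm $O(t^{-j-(k+l)/2})$ on these spaces, for $k,l\le2$.

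Let $\cH=H^2(\langle x\rangle^\beta dx)$. For $\psi\in C_c^\infty$, the map $t\mapsto G(t)\psi$ is smooth from $(0,\infty)$ to $\cH$. Moreover $G(t)\psi\to G(0)\psi$ in $L^2(\langle x\rangle^\beta dx)$ as $t\to0$, because it converges in $L^2$ and is bounded for a larger weight. We extend $G(t)$ to $\cH'$ by $\langle G(t)f,\psi\rangle=\langle f,G(t)\psi\rangle$. Note that $\na^l\cX\subset\cH'$ for $l\le2$.

For $\theta\in\{\frac14,\frac12\}$ put
\[
[f]_\theta=\sup_{h\ne0}|h|^{-\theta}\|f(\cdot+h)-f\|_{\cX},\qquad|f|_t=\|f\|_{\cX}+t^{\theta/2}[f]_\theta.
\]
As $[f]_\theta\ls\|f\|_{\cX}^{1-\theta}\|\na f\|_{\cX}^\theta$, the above bounds give
\begin{equation}\label{G}
\|\p_\tau^jG(\tau)\na^lf\|_{\cX}+\tau^{\theta/2}|\p_\tau^jG(\tau)\na^lf|_1\ls\tau^{-j-l/2}\|f\|_{\cX}
\end{equation}
for $0<\tau\le1$, $j\le1$ and $l\le2$. The next lemma handles a moving density. From now on $\tau$ stands for $1-t$.

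\begin{lem}\label{duh}
Let $\rho(t)\in\cD$ solve $\p_t\rho+\dive(\rho u)=0$, with $\sqrt t\,\|u(t)\|_{L^\infty}\le\e\le1$ on $(0,1]$, and let $G=G_{\rho(1)}$. Let $t_0\in\{0,\frac12\}$, and let $z\in C((t_0,1];L^2_{\rm loc})$ be divergence free with
$D=\sup_{t_0<t\le1}t^{-s/2}|z(t)|_t<\infty$. Suppose that
\[
\p_t(\rho z+r)+\dive(\rho u\otimes z)-\D z+\na q=g,\qquad(\rho z+r)|_{t=t_0}=m
\]
holds against divergence free test fields. Here $m\in\cH'$, $r,g\in L^1(t_0,t_1;\cH')$ for all $t_1<1$, and $\|G(\tau)r(t)\|_{\cX}\to0$ as $t\to1$. Then
\[
|z(1)|_1\le|G(1-t_0)m|_1+\int_{t_0}^1\bigl(|G(\tau)g(t)|_1+|G'(\tau)r(t)|_1\bigr)\,dt+C\e^\theta D.
\]
\end{lem}

\begin{proof}
Put $\sigma=\rho(1)$ and let $\psi\in C_c^\infty$. By Lemma \ref{dens} we may use the test field $G(\tau)\psi$, and $\langle z,\D G(\tau)\psi\rangle=\langle\sigma z,G'(\tau)\psi\rangle$. Thus, for almost every $t_1<1$,
\begin{multline*}
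\langle(\rho z+r)(t_1),G(1-t_1)\psi\rangle=\langle G(1-t_0)m,\psi\rangle\\
+\int_{t_0}^{t_1}\bigl\langle G(\tau)\bigl(g-\dive(\rho u\otimes z)\bigr)-G'(\tau)\bigl(r+(\rho-\sigma)z\bigr),\psi\bigr\rangle\,dt.
\end{multline*}
As $t_1\to1$, $(\rho z)(t_1)\rightharpoonup\sigma z(1)$ in $L^2(\langle x\rangle^{-\beta}dx)$. So the left side tends to $\langle z(1),\sigma G(0)\psi\rangle=\langle z(1),\psi\rangle$.

We have $\rho(t)-\sigma=\dive h$, where $h=\int_t^1\rho u\,dt'$ and $\|h\|_{L^\infty}\ls\e\tau$. Let $z_\ell$ be a mollification of $z$ at the scale $\ell=\e\tau$. Then
\[
(\rho-\sigma)z=(\rho-\sigma)(z-z_\ell)-h\cdot\na z_\ell+\dive(h\otimes z_\ell).
\]
The first two terms are $O(\ell^\theta[z]_\theta)$ in $\cX$, and $\|h\otimes z_\ell\|_{\cX}\ls\ell\|z\|_{\cX}$. By \eqref{G},
\begin{align*}
|G'(\tau)((\rho-\sigma)z)|_1+|G(\tau)\dive(\rho u\otimes z)|_1&\ls\e^\theta\tau^{\frac\theta2-1}[z]_\theta+\e\tau^{-\frac{1+\theta}2}t^{-\frac12}\|z\|_{\cX}\\
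&\ls\e^\theta D\,\tau^{\frac\theta2-1}t^{\frac{s-1}2}.
\end{align*}
The last function is integrable on $(0,1)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Take $\theta=\frac12$ and $z=u-u_L$. For $T<T^*$ set
\begin{align*}
Z(T)=\sup_{0<t\le T}\Bigl(&t^{-\frac s2}\bigl(|z|_t+t|D_tu|_t+\|(\sqrt t\,\na u,t\na^2u,t\na\pi)\|_{\cX}\bigr)\\
&+\sqrt t\,\|u\|_{L^\infty}+t\|\na u\|_{L^\infty}\Bigr).
\end{align*}
Since $H^2\subset\cX$ and $z(0)=0$, the function $Z$ is continuous and $Z(0+)=0$. We claim that
\begin{equation}\label{boot}
Z(T)\le1\quad\Longrightarrow\quad Z(T)\ls N+Z(T)^{3/2}.
\end{equation}
By scaling, it suffices to assume $Z:=Z(1)\le1$ and to bound each term at $t=1$ by a multiple of $A:=N+Z^{3/2}$.

\step{Estimate for $z$} We have
\[
\rho D_tz-\D z+\na\pi=g:=(1-\rho)\D u_L-\rho u\cdot\na u_L,
\]
and $\|g\|_{\cX}\ls Nt^{s/2-1}$ by \eqref{heat}. Since $s>0$, Lemma \ref{duh} with $t_0=0$ and $r=m=0$ gives $|z(1)|_1\ls A$. By scaling, $\|z(\frac12)\|_{\cX}\ls A$ as well.

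\step{Estimate for $D_tu$} As in \cite{Hoff,Z}, we apply $D_t$ to the momentum equation. Write $D_tu=w+v$, with $w=\PP D_tu$ and $v=\QQ(u\cdot\na u)$. Since $\D v$ is a gradient,
\[
\rho D_tw-\D w+\na q=g:=-\D u\cdot\na u-2\sum_i\p_iu\cdot\na\p_iu+\sum_i\p_i\pi\na u^i-\rho D_tv.
\]
The identity $\dive(u\cdot\na u_t)=\dive(u_t\cdot\na u)$ gives $\p_tv=2\QQ(u_t\cdot\na u)$. Hence $\|(v,\na v,\p_tv,g)\|_{\cX}\ls Z^2$ on $[\frac12,1]$. At time $\frac12$ we have
\[
m:=\rho w=\D z+\D u_L-\na\pi-\rho v,
\]
so $|G(\frac12)m|_1\ls A$ by \eqref{G} and the previous step. Lemma \ref{duh} with $t_0=\frac12$ gives $|w(1)|_1\ls A$. Therefore $|D_tu(1)|_1\ls A$.

\step{The remaining terms} We use $\D u=\PP(\rho D_tu)$ and $\na\pi=-\QQ(\rho D_tu)$ at $t=1$. These give $\|(\na^2u,\na\pi)\|_{\cX}\ls A$. Next, $\|\na z\|_{\cX}+\|z\|_{L^\infty}\ls\|(z,\na^2z)\|_{\cX}$, so \eqref{heat} yields $\|\na u\|_{\cX}+\|u\|_{L^\infty}\ls A$. Since $s<1/6$, \eqref{mean} shows that for $j\ge0$
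\begin{equation}\label{high}
\|\D_ju\|_{L^\infty}\ls2^{-2j}\sup_y2^{3j}\int_{B(y,2^{-j})}|D_tu|\,dx\ls2^{-4j/3}A.
\end{equation}
Thus $\|\na u\|_{L^\infty}+\|\na u\|_{\dot C^{1/3}}\ls A$, and \eqref{boot} is proved.

For small $N$, continuity gives $Z(T)\ls N$ for all $T<T^*$. Testing the momentum equation with $u_t$ gives $\frac d{dt}\|\na u\|_{L^2}^2\le\kappa\|u\|_{L^\infty}^2\|\na u\|_{L^2}^2$, so $T^*=\infty$. This proves \eqref{est2} and the last two bounds in \eqref{est1}. For the first bound, use $\|u\|_{L^\infty}\ls Nt^{-1/2}$ when $2^j\sqrt t\ge1$, and $\|\D_jz\|_{L^\infty}\ls2^{j(1+s)}t^{s/2}N\le2^jN$ otherwise.

Finally, on $[\frac12,1]$ we have $\|S_0u_t\|_{L^\infty}\ls N$ and, by \eqref{mean}, $\|\D_ju_t\|_{L^\infty}\ls2^{2j/3}N$ for $j\ge0$. With \eqref{high} this gives, for $k=0,1$,
\[
\|\na^k(u(t)-u(1))\|_{L^\infty}\ls N\tau+N\sum_{j\ge0}2^{jk}\min(2^{-4j/3},\tau2^{2j/3})\ls N\tau^{\frac23-\frac k2}.
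\]
By scaling, $\|u\|_*\ls N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
Take $\theta=\frac14$, $z=\tilde u-u$ and $d=\tilde\rho-\rho$. By assumption, $D=\sup_{t>0}t^{-s/2}|z(t)|_t$ is finite. As in \cite{HSWZ,HSWZZ}, $\|\na u\|_{L^\infty}$ need not be integrable in time, and we estimate $d$ in a negative norm by duality.

\step{Estimate for $d$} We have $\p_td+\dive(du+\tilde\rho z)=0$ and $d(0)=0$. For $0<t'\le t$ let $\Phi_{t,t'}$ be the flow of $u$ from time $t'$ to time $t$. It preserves measure, and it and its inverse have Lipschitz constant at most $(t/t')^{\e_1}$. For $\psi\in C_c^\infty$,
\[
\langle d(t),\psi\rangle=\langle d(t_0),\psi\circ\Phi_{t,t_0}\rangle+\int_{t_0}^t\langle(\tilde\rho z)(t'),\na(\psi\circ\Phi_{t,t'})\rangle\,dt'.
\]
Now $d(t_0)$ is the divergence of a field of size $O(\sqrt{t_0})$ in $L^\infty$. So the first term on the right is $O(t_0^{1/2-\e_1})$, and letting $t_0\to0$ gives
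\[
d=\dive H,\qquad H(t)=-\int_0^t\bigl((\tilde\rho z)(t')\cdot\na\Phi_{t,t'}\bigr)\circ\Phi_{t,t'}^{-1}\,dt'.
\]
Changing variables in \eqref{X}, we find for small $\e_1$ that
\[
\|H(t)\|_{\cX}\ls\int_0^t(t/t')^{3\e_1}\|z(t')\|_{\cX}\,dt'\ls Dt^{1+s/2}.
\]
For Lipschitz $\varphi$ we have $d\varphi=\dive(H\varphi)-H\cdot\na\varphi$. So \eqref{G} gives, for $j,l\le1$,
\begin{equation}\label{dphi}
|\p_\tau^jG(\tau)\na^l(d\varphi)|_1\ls Dt^{1+\frac s2}\tau^{-j-\frac l2-\frac18}\bigl(\tau^{-\frac12}\|\varphi\|_{L^\infty}+\|\na\varphi\|_{L^\infty}\bigr).
\end{equation}

\step{Estimate for $z$} For $t<1$ let $v(t)=e^{\tau\D}u(1)$, $w=u-v$ and $\varphi=\p_tv+u\cdot\na v$. Since $\|u\|_*\le\e_1$, for $k=0,1$ we have
\begin{equation}\label{wphi}
\|\na^kw\|_{L^\infty}\ls\e_1t^{-\frac{1+k}2}\tau^{\frac23-\frac k2},\qquad\|\na^k\varphi\|_{L^\infty}\ls\e_1t^{-\frac{1+k}2}\tau^{-\frac13-\frac k2}.
\end{equation}
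Also $\|\na v\|_{L^\infty}\le\e_1$. We take the difference of the two momentum equations and subtract the identity
\[
\p_t(dv)+\dive\bigl((du+\tilde\rho z)\otimes v\bigr)=d\varphi+\tilde\rho z\cdot\na v.
\]
The result is the following equation, with zero initial value:
\begin{gather*}
\p_t(\tilde\rho z+dw)+\dive(\tilde\rho\tilde u\otimes z)-\D z+\na q=g,\\
g=-\dive(\tilde\rho z\otimes w)-\tilde\rho z\cdot\na v-\dive(du\otimes w)-d\varphi.
\end{gather*}
Let $G=G_{\tilde\rho(1)}$. From \eqref{G}, \eqref{dphi} and \eqref{wphi} we obtain
\begin{align*}
|G'(\tau)(dw)|_1+|G(\tau)(d\varphi)|_1&\ls\e_1Dt^{\frac s2}\tau^{-\frac56-\frac18},\\
|G(\tau)(g+d\varphi)|_1&\ls\e_1Dt^{\frac{s-1}2}\tau^{-\frac13-\frac18},
\end{align*}
and $|G(\tau)(dw)|_1=O(\tau^{1/24})$ as $t\to1$. Both right sides are integrable on $(0,1)$. The same decompositions show that $dw,g\in L^1(0,t_1;\cH')$ for $t_1<1$. Lemma \ref{duh}, applied to $(\tilde\rho,\tilde u)$ with $r=dw$, gives $|z(1)|_1\ls\e_1^{1/4}D$. By scaling, $D\ls\e_1^{1/4}D$. For small $\e_1$ this forces $z=0$, and then $d=0$.
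\end{proof}

\section{The proof of Theorem \ref{thm2}}\label{S4}

Fix $p\in(p_*,3)$ and $\gamma$ with $\frac3p-1<\gamma<\frac{2-\sqrt2}4$. We write $X=r\omega$ with $\omega\in\Sp$, and regard functions on $\Sp$ as homogeneous of degree zero. We begin with a singular solution of a complex elliptic equation, in the spirit of Frehse's example \cite{Fr}. Put
\[
c=\tfrac12-\gamma,\qquad c'=c^2-\tfrac18>0,\qquad\omega^\perp=e_3\times\omega,
\]
and define
\[
K_\pm=(\omega\pm c\,\omega^\perp)\otimes(\omega\pm c\,\omega^\perp)+c'(I-\omega\otimes\omega),\qquad K_0=K_--iK_+.
\]
The real matrices $K_\pm$ are smooth and positive definite on $\Sp$. The assumption $p>p_*$ is needed precisely to have $c'>0$.

\begin{lem}\label{sing}
If $K$ is a smooth complex matrix field on $\Sp$ which is uniformly close enough to $K_0$, there are $\mu$ with $-\frac12<\re\mu<1-\frac3p$ and $0\ne g\in C^\infty(\Sp)$ such that $\dive(K\na(r^\mu g))=0$ in $\R^3\setminus\{0\}$.
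\end{lem}

\begin{proof}
Let $\Lambda=r\p_r$ and $\p_\varphi=X_1\p_2-X_2\p_1$. A direct computation gives
\[
r^2\dive(K_\pm\na\,\cdot\,)=\Lambda(\Lambda+1)+c^2\p_\varphi^2+c'\D_{\Sp}\pm c(2\Lambda+1)\p_\varphi.
\]
On $\Pi_0=r^{-\gamma}(\omega_1+i\omega_2)$ this operator acts as multiplication by
\[
-\gamma(1-\gamma)-c^2-2c'\pm2ic^2=2c^2(-1\pm i).
\]
Since $(-1-i)-i(-1+i)=0$, we get $\dive(K_0\na\Pi_0)=0$.

In general, $-\dive(K\na(r^\mu g))=r^{\mu-2}T_K(\mu)g$, where $T_K(\mu):H^1(\Sp)\to H^{-1}(\Sp)$ is given by
\[
\langle T_K(\mu)g,h\rangle=\int_{\Sp}K(\na_{\Sp}g+\mu g\omega)\cdot\bigl(\na_{\Sp}h-(1+\mu)h\omega\bigr).
\]
For $K$ near $K_0$, the choice $h=\bar g$ shows that $T_K(-\frac12)$ is coercive. The difference $T_K(\mu)-T_K(-\frac12)$ is compact. By the analytic Fredholm theorem, $T_{K_0}(\mu)$ is invertible on every sufficiently small circle centered at $-\gamma$. Fix such a circle inside the required strip. For $K$ near $K_0$, the inverses $T_K(\mu)^{-1}$ are uniformly bounded on it.

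If $T_K(\mu)$ were invertible in the whole disc, the maximum principle would give the same bound for $T_K(-\gamma)^{-1}$. This is impossible for $K$ close enough to $K_0$, because $T_{K_0}(-\gamma)$ has a nontrivial kernel. As the index is zero, $T_K(\mu)$ has a nontrivial kernel for some $\mu$ in the disc. Its elements are smooth by ellipticity.
\end{proof}

We next realize such a $K$ as a permeability, as in the derivation of Darcy's law by homogenization \cite{SP}. Let $\varrho>0$ be smooth on $\T^3=\R^3/\mathbb Z^3$, and let $\re\la>0$. For $\xi\in\mathbb C^3$, the cell problem
\begin{equation}\label{cell}
\la\varrho W_\xi-\D_yW_\xi+\na_yQ_\xi=\xi,\qquad\dive_yW_\xi=0,\qquad\int_{\T^3}Q_\xi\,dy=0
\end{equation}
has a unique periodic solution. It is smooth, linear in $\xi$, and depends smoothly on any parameters in $\varrho$. Define $K[\la\varrho]\xi=\int_{\T^3}W_\xi\,dy$. Then
\begin{equation}\label{cellen}
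\xi\cdot\overline{K[\la\varrho]\xi}=\la\int_{\T^3}\varrho|W_\xi|^2\,dy+\int_{\T^3}|\na W_\xi|^2\,dy.
\end{equation}
A nonzero constant is not a periodic gradient. Hence $W_\xi\ne0$ for $\xi\neq0$, and \eqref{cellen} has positive real part.

\begin{lem}\label{real}
There are $\la$ with $\re\la>0$ and a smooth function $\varrho\ge1$ on $\Sp\times\T^3$ such that the conclusion of Lemma \ref{sing} holds for $K(\omega)=K[\la\varrho(\omega,\cdot)]$.
\end{lem}

\begin{proof}
We place thin tubes of light fluid in a heavy background. The tubes are arranged like the Mikado flows of \cite{DS}.

Use a fine partition of unity on $\Sp$, diagonalize $K_\pm$ at one point of each piece, and perturb the eigenvectors. This shows that $K_0$ is uniformly as close as we wish to a finite sum $\sum_j\zeta_ja_j(\omega)\,\xi_j\otimes\xi_j$. Here $\zeta_j\in\{1,-i\}$, the $a_j$ are smooth and positive, and the $\xi_j$ are unit vectors with rational directions.

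Let $F(\zeta)$ be the integral of $(\zeta-\D)^{-1}1$ over the unit disc, with Dirichlet boundary condition. We have $F(0)>0$, and by the spectral theorem $idF(id)\to\pi$ as $d\to+\infty$. Set $d_j=0$ if $\zeta_j=1$, and take $d_j$ large if $\zeta_j=-i$. Then
\[
K_1(\omega)=\sum_j\frac{F(id_j)}{|F(id_j)|}\,a_j(\omega)\,\xi_j\otimes\xi_j
\]
is still as close to $K_0$ as we wish.

By generic translations, choose disjoint closed geodesics in $\T^3$ with directions $\xi_j$. Let $\ell_j$ be their lengths. Let $T_j(\omega)$ be the open tube around the $j$th geodesic whose radius $r_j(\omega)$ is given by
\[
\ell_jr_j(\omega)^4|F(id_j)|=c_1a_j(\omega).
\]
The constant $c_1>0$ is so small that the closed tubes lie in fixed disjoint tubular neighborhoods of the geodesics, which miss some closed ball. Choose smooth functions $\varrho_*,\chi\ge0$ on $\Sp\times\T^3$ such that $\varrho_*=d_j/r_j(\omega)^2$ in $T_j(\omega)$, and such that $\chi(\omega,\cdot)$ vanishes exactly on the closed tubes. Set
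\[
\varrho_n=n^{-1}+\varrho_*+n\chi,\qquad\la_n=e^{i(\pi/2-1/n)}.
\]
We claim that $K[\la_n\varrho_n(\omega,\cdot)]\to c_1K_1(\omega)$ uniformly in $\omega$.

Let $\omega_n\to\omega$, fix $\xi$, and let $W_n$ be the corresponding solutions of \eqref{cell}. By \eqref{cellen}, $\int(\varrho_n|W_n|^2+|\na W_n|^2)\ls\|W_n\|_{L^2}$. For large $n$ we have $\varrho_n\ge1$ on a fixed ball, so $W_n$ is bounded in $H^1$ by Poincar\'e's inequality. Any weak limit $W$ is divergence free and vanishes outside the tubes $T_j(\omega)$.

Let $y'\in\R^2$ be the transverse coordinates in $T_j(\omega)$. Testing $\dive W=0$ with $y'$ shows that $\int_{T_j}W$ is parallel to $\xi_j$. Next test \eqref{cell} with $\phi(y')\xi_j$, where $\phi\in C_c^\infty(\{|y'|<r_j\})$, and let $n\to\infty$. We find that the integral $\widetilde W(y')$ of $W\cdot\xi_j$ in the axial direction solves
\[
(id_jr_j^{-2}-\D_{y'})\widetilde W=\ell_j\,\xi\cdot\xi_j,\qquad\widetilde W\in H_0^1(\{|y'|<r_j\}).
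\]
Therefore $\int_{T_j}W=\ell_jr_j^4F(id_j)(\xi\cdot\xi_j)\xi_j$, which proves the claim. It remains to take $\la=\la_n/n$ and $\varrho=n\varrho_n$ with $n$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
Take $\la,\varrho,\mu,g$ from Lemma \ref{real}. Let $0\le\zeta\le1$ be smooth, equal to $0$ near the origin and to $1$ for $|X|\ge1$. Extend $\varrho$ to $\R^3\times\T^3$ by
\[
\varrho(X,y)=1+\zeta(X)\bigl(\varrho(X/|X|,y)-1\bigr).
\]
Set $\kappa=\max\varrho$ and $\rho_L(x)=\varrho(x/L,x)$. Every derivative of $\rho_L$ is bounded uniformly in $L\ge1$.

The matrix $K(X)=K[\la\varrho(X,\cdot)]$ is smooth, and homogeneous of degree zero for $|X|\ge1$. It is uniformly elliptic by \eqref{cellen}. Since $\dive(K\na(\zeta r^\mu g))\in C_c^\infty$, the Lax-Milgram lemma and elliptic regularity give $\Pi_1$, with $\na\Pi_1\in H^\infty$, such that $\Pi=\zeta r^\mu g+\Pi_1$ solves $\dive(K\na\Pi)=0$ in $\R^3$. Put $E=-\na\Pi$ and $J=KE$. The bounds on $\re\mu$ imply that, for every $k$,
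\begin{equation}\label{E}
E\in W^{k,p}\cap W^{k,4},\qquad\na E\in H^k,\qquad\langle X\rangle^{-1}E\in L^2,\qquad E\notin L^2.
\end{equation}
In particular $J\ne0$. After multiplying $\Pi$ by a constant, we can find a real $\psi\in C_c^\infty$ with $\int J\cdot\psi=1$.

Let $(V,q)(X,\cdot)$ be the solution of \eqref{cell} with density $\varrho(X,\cdot)$ and $\xi=E(X)$. The mean of $V$ is $J$, so $\Psi=(-\D_y)^{-1}\curl_yV$ satisfies $\curl_y\Psi=V-J$. Define
\begin{align*}
U^{\rm a}(x)&=J(x/L)+\curl\bigl[\Psi(x/L,x)\bigr]=(V+L^{-1}\curl_X\Psi)(x/L,x),\\
\pi^{\rm a}(x)&=L\Pi(x/L)+q(x/L,x).
\end{align*}
Then $\dive U^{\rm a}=0$, $U^{\rm a}\in W^{3,p}$ and $\|U^{\rm a}\|_{W^{2,4}}\ls L^{3/4}$.

Let $f=\la\rho_LU^{\rm a}-\D U^{\rm a}+\na\pi^{\rm a}$. The terms of order zero in $1/L$ cancel by \eqref{cell}. Each remaining term has a factor $L^{-1}$ and at least one $X$-derivative of $V$, $\Psi$ or $q$. For $k\ge1$ and $l\ge0$,
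\[
\sup_y|\na_X^k\na_y^l(V,\Psi,q)|\le C_{k,l}\Bigl(\langle X\rangle^{-1}|E|+\sum_{1\le i\le k}|\na^iE|\Bigr),
\]
and the right side is in $L^2$ by \eqref{E}. Hence $\|f\|_{H^k}\le C_kL^{1/2}$ for all $k$. The field $U^{\rm c}=R_{\rho_L}(\la)f$ obeys the same bounds. This follows by induction from the $L^2$ estimate and from $-\D U^{\rm c}=\PP(f-\la\rho_LU^{\rm c})$.

Now $U_L=U^{\rm a}-U^{\rm c}$ solves the required equation and satisfies the $W^{2,4}$ bound. In $L^{-3}\int U_L\cdot\psi(x/L)\,dx$, the term $J(x/L)$ contributes $1$. The curl contributes $O(1/L)$ after an integration by parts, and $U^{\rm c}$ contributes $O(1/L)$ by the Cauchy-Schwarz inequality.
\end{proof}

It remains to pass from linear to nonlinear growth, following a familiar scheme (see for example \cite{Gr}). We have no bound for the linear flow in $L^p$. But $U_L\in L^4$, so the quadratic errors lie in $L^2$, where the linear flow does not grow. The error made by truncating $U_L$ is treated in a weighted space. Below, $m$ is either $1$ or $\langle x-y\rangle^{-1}$ with $y\in\R^3$. We write $\|f\|_m^2=\int m|f|^2dx$ and $\|u\|_{\rm ul}=\sup_y\|u\|_{L^3(B(y,1))}$.

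\begin{lem}\label{wen}
Let $\rho_0\in\cD$ be Lipschitz. There are $\e_*,c,C>0$, depending only on $\kappa$ and on a bound for $\|\na\rho_0\|_{L^\infty}$, with the following property. If $\|\rho-\rho_0\|_{L^\infty}+\|u\|_{\rm ul}\le\e_*$, and if $z\in H^1_tL^2\cap L^2_tH^2$ is divergence free and solves $\rho D_tz-\D z+\na q=F$ with $F\in L^2_tL^2$, then
\[
\frac d{dt}\|(z,\na z)\|_m^2+c\|\na^2z\|_m^2\le C\|(z,\na z,F)\|_m^2.
\]
\end{lem}

\begin{proof}
Write $\rho_0z_t-\D z+\na q=F'$, where $F'=F-(\rho-\rho_0)z_t-\rho u\cdot\na z$. Sobolev's inequality on unit cubes gives
\[
\|F'\|_m\le\|F\|_m+C\e_*\|(z_t,\na z,\na^2z)\|_m.
\]
Since $\dive z=0$,
\[
\dive(\rho_0^{-1}\na q)=\dive F'',\qquad F''=\rho_0^{-1}F'+\na\rho_0^{-1}\times\curl z.
\]
This equation has a real coefficient. By De Giorgi's H\"older estimate \cite[Chapter 8]{GT} and Caccioppoli's inequality, the map $F''\mapsto\na q$ satisfies the assumptions of Lemma \ref{schur} with some $\beta_1>1$, for any center. Hence $\|\na q\|_m\ls\|(F',\na z)\|_m$.

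We multiply the equation by $mz_t$ and use $|\na m|\le m$. This gives
\[
\frac d{dt}\|(z,\na z)\|_m^2+\|z_t\|_m^2\ls\|(z,\na z,F')\|_m^2.
\]
Moreover $\|\na^2z\|_m\ls\|\D z\|_m\ls\|(z_t,\na z,F')\|_m$. For small $\e_*$ the lemma follows by absorption.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P5}]
Let $\eta,\delta'\in(0,1)$, to be chosen. Take a divergence free $\widetilde U\in C_c^\infty$ with $\|\widetilde U-U_L\|_{W^{3,p}}\le\delta'$. Let $\rho_0=1+\chi(\rho_L-1)$, where $\chi\in C_c^\infty$ equals $1$ on the support of $\widetilde U$, $0\le\chi\le1$ and $|\na\chi|\le1$. Set
\[
v(t)=\eta L^{-3/4}\re\bigl(e^{\la(t-T)}\widetilde U\bigr),\qquad h(t)=\eta e^{(t-T)\re\la}.
\]
In what follows, $C$ is independent of $L,T,\eta,\delta'$, and $C_T$ may also depend on $T$. On $[0,T]$,
\[
\|(v,v_t)\|_{W^{2,4}}\le Ch(t),\qquad f:=\PP(\rho_0v_t-\D v)\in H^\infty,\qquad\|f\|_{L^p}\le C\delta'.
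\]
Let $(\rho,u)$ be the smooth solution with data $(\rho_0,v(0))$, and let $\Phi_t$ be its flow. The required bound for $u_0=v(0)$ is clear.

Let $(z,d_2)$ solve the following linear system with zero data:
\[
\rho D_tz-\D z+\na q_2=-d_2v_t-\rho z\cdot\na v-f,\quad\dive z=0,\quad D_td_2=-z\cdot\na\rho_0.
\]
The coefficients are smooth and $d_2$ is a time integral of $z$ along the flow. So standard $L^2$ theory gives a solution $z\in H^1_tL^2\cap L^2_tH^2$ on compact subintervals of $[0,T^*)$. Then $w=u-v-z$ and $d_1=\rho-\rho_0-d_2$ have zero data and satisfy
\[
\rho D_tw-\D w+\na q_1=-d_1v_t-\rho(v+w)\cdot\na v,\qquad D_td_1=-(v+w)\cdot\na\rho_0.
\]
Let $[0,T')$, with $T'\le\min(T,T^*)$, be the largest interval on which
\begin{equation}\label{bs}
\|\Phi_t-{\rm id}\|_{L^\infty}+\|u(t)\|_{\rm ul}<\e',\qquad\|w(t)\|_{H^1}<h(t).
\end{equation}
Since $\|\rho-\rho_0\|_{L^\infty}\le C\|\Phi_t-{\rm id}\|_{L^\infty}$, we can fix $\e'\le1$, independently of $L,T,\eta,\delta'$, so that Lemma \ref{wen} applies on this interval.

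\step{Estimate for $w$} By \eqref{bs}, $\|d_1(t)\|_{L^4}\le C\int_0^th\le Ch(t)$. So the right side of the equation for $w$ is $O(h^2)$ in $L^2$. The energy identity gives $\|w(t)\|_{L^2}^2+\int_0^t\|\na w\|_{L^2}^2\le Ch(t)^4$. Integrating the inequality of Lemma \ref{wen} with $m=1$, we get
\[
\|w(t)\|_{H^1}^2+\int_0^t\|w\|_{H^2}^2\,dt'\le Ch(t)^4.
\]
Summing over time intervals of length one yields $\int_0^t\|w\|_{L^\infty}dt'\le C\eta^2$.

\step{Estimate for $z$} Let $m=\langle x-y\rangle^{-1}$. Since $p<3$, H\"older's inequality gives $\|f\|_m\le C\delta'$. Particles move by at most $1$, so $\|d_2(t)\|_m\le C\int_0^t\|z\|_m\,dt'$. By Lemma \ref{wen} and Gronwall's inequality, uniformly in $y$,
\[
\|z(t)\|_{H^1(B(y,1))}^2+\int_0^t\|z\|_{H^2(B(y,1))}^2\,dt'\le C_T\delta'^2.
\]

\step{Conclusion} By \eqref{bs} we have $|\Phi_t(y)-y|\le\int_0^t\|u\|_{L^\infty(B(y,1))}dt'$. The two estimates therefore give, on $[0,T')$,
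\[
\|\Phi_t-{\rm id}\|_{L^\infty}+\|u(t)\|_{\rm ul}\le C\eta+C_T\delta',\qquad\|w(t)\|_{H^1}\le C\eta h(t).
\]
Fix $\eta$ small, independently of $L$ and $T$, and then take $\delta'$ small. This improves \eqref{bs} by a factor of two. Lemma \ref{wen}, applied to $u$ itself with $m=1$ and $F=0$, shows that $\|u\|_{H^1}$ is bounded on $[0,T')$. Hence $T'<T^*$, and $T'=T$ by continuity. Finally,
\[
L^{-3}\int u(T)\cdot\psi(x/L)\,dx\ge\eta L^{-3/4}(1-C/L)-C\eta^2L^{-3/2}-C_T\delta'.
\]
This is at least $\frac\eta2L^{-3/4}$ if $L$ is large and $\delta'$ is small enough in terms of $L$ and $T$.
\end{proof}

\section{The proof of Theorem \ref{thm3}}\label{S5}

Now $-1<s<0$. Fix $\beta_1\in(\beta,3)$. The multipliers $\la R_1(\la)=\la(\la-\D)^{-1}\PP$, $\la\in\Sigma_{\pi/4}$, are uniformly bounded on $L^2(|x|^adx)$ for $|a|\le\beta_1$. If $\kappa-1$ is small, the series
\[
R_\sigma(\la)=R_1(\la)\sum_{k\ge0}\bigl((1-\sigma)\la R_1(\la)\bigr)^k
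\]
shows that $(R_{\beta_1})$ holds.

Consider a smooth solution, and put $m_0=\PP(\rho_0u_0)$ and $N=\|m_0\|_{\cB_{p,\infty}}$. We repeat the proof of Proposition \ref{P2} with $u_L=0$ and $z=u$. We still have $Z(0+)=0$, because $s<0$. Only the first step changes. By \eqref{emb} and $-1<s<0$, a splitting into low and high frequencies gives
\[
m_0=S_0m_0+\dive M,\qquad\|S_0m_0\|_{\cX}+\|M\|_{\cX}\ls N.
\]
Thus $|G(1)m_0|_1\ls N$ by \eqref{G}. Lemma \ref{duh} with $g=r=0$ then gives $|u(1)|_1\ls N+Z^{3/2}$. The rest of the proof of \eqref{boot}, and the H\"older bound, use only $-1<s<1/6$. So for small $N$ the solution is global, and $\sup_TZ(T)+\|u\|_*\ls N$.

For general data, choose $\rho_0^n$ as in Section \ref{S2}, and approximate $m_0$ by $m_0^n$ as in \eqref{app}. Then $m_0^n\to m_0$ in $\mathcal S'$. Take $u_0^n=G_{\rho_0^n}(0)m_0^n\in H^\infty$, which satisfies $\PP(\rho_0^nu_0^n)=m_0^n$. The bound $\|u^n(t)\|_{\cX}^2\ls t^s$ is integrable at $t=0$, so we can pass to the limit as before. Proposition \ref{P3} gives uniqueness. \qed

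\begin{rmk}
The solutions of \cite{HSWZZ} satisfy
\[
t^{\frac12-\frac3{2r}}\|(u,\sqrt t\,\na u)\|_{L^r}\le C\e_0\qquad\text{for }r=p\text{ and }r=\infty.
\]
Normalize the density by \eqref{scal}. Then \eqref{two} with $\ell=\sqrt t$ shows that they satisfy \eqref{class} with $u_L=0$, provided $\e_0$ is small.
\end{rmk}

\appendix
\section{Tool box on weighted spaces}\label{SA}

We denote by $\D_j$ and $S_j$ the homogeneous Littlewood-Paley blocks and low frequency cut-offs, as in \cite{BCD}. The norm of $\dot B^a_{p,r}$ is the $\ell^r$ norm of $2^{ja}\|\D_jf\|_{L^p}$, and its elements satisfy $f=\sum_j\D_jf$.

For $|a|<3$, $|x-y|^a$ and $\langle x-y\rangle^a$ are $A_2$ weights, uniformly in $y$. So Mikhlin multipliers are bounded on the corresponding $L^2$ spaces \cite[Chapter V]{St}, and hence on $\cX$. This applies to $\PP$ and $\na^2\D^{-1}$. It also gives $\|\na f\|\ls\ell^{-1}\|f\|+\ell\|\D f\|$ in these norms, for all $\ell>0$.

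The norm of $\cX$ is translation invariant. For $\ell>0$ and $2\le p<6/(3-\beta)$, H\"older's inequality gives
\begin{equation}\label{two}
\ell^{-3}\int_{B(y,\ell)}|f|\,dx\ls\ell^{-1-s}\|f\|_{\cX},\qquad\|f\|_{\cX}\ls\ell^{1+s}\|f\|_{L^\infty}+\ell^{1+s-\frac3p}\|f\|_{L^p}.
\end{equation}
Convolution with a Schwartz kernel at scale $\ell$ is controlled in $L^\infty$ by the supremum of the averages over balls of radius $\ell$. With Bernstein's inequality, \eqref{two} therefore implies
\begin{equation}\label{emb}
\|(\D_jf,S_jf)\|_{L^\infty}\ls2^{j(1+s)}\|f\|_{\cX},\qquad\|\D_jf\|_{\cX}\ls2^{-js}\|f\|_{\cB_{p,\infty}}.
\end{equation}
Summing over $j$, we obtain for $k\ge1$ and $l\ge0$
\begin{equation}\label{heat}
t^{\frac{k-s}2}\|\na^ke^{t\D}f\|_{\cX}+t^{\frac{1+l}2}\|\na^le^{t\D}f\|_{L^\infty}\ls\|f\|_{\cB_{p,\infty}}.
\end{equation}
Also $\|\D_jf\|_{\cX}+\|f-S_jf\|_{\cX}\ls2^{-j/2}[f]_{1/2}$. Write $f=S_0f+\sum_{0\le k<j}\D_kf+(f-S_jf)$ and use \eqref{two} and \eqref{emb}. For $s\le1/6$ and $j\ge0$ this yields
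\begin{equation}\label{mean}
\sup_y2^{3j}\int_{B(y,2^{-j})}|f|\,dx\ls2^{2j/3}\bigl(\|f\|_{\cX}+[f]_{1/2}\bigr).
\end{equation}

\begin{lem}\label{schur}
Let $T$ be bounded and symmetric on $L^2$. Suppose that $\|Tf\|_{L^2(B_r)}^2\le C(r/R)^{\beta_1}\|f\|_{L^2}^2$ whenever $r<R$ and $f=0$ in $B_R$. Then $T$ is bounded on $L^2(|x|^adx)$ and on $L^2(\langle x\rangle^adx)$ for $|a|<\beta_1$.
\end{lem}

\begin{proof}
Let $\chi_j$ be the indicator function of $\{2^j\le|x|<2^{j+1}\}$. The assumption and the symmetry give $\|\chi_jT\chi_k\|_{L^2\to L^2}\ls2^{-\beta_1|j-k|/2}$. Since $2^{(aj-\beta_1|j|)/2}$ is summable, Young's inequality for sequences gives the first assertion. For the second, merge the annuli with $j\le0$ into one ball.
\end{proof}

\begin{lem}\label{dens}
Divergence free fields of class $C_c^\infty$ are dense among the divergence free fields of $\cH$. Moreover, if $z\in L^2(\langle x\rangle^{-\beta}dx)$ is divergence free and $\na q\in L^2(\langle x\rangle^\beta dx)$, then $\langle z,\na q\rangle=0$.
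\end{lem}

\begin{proof}
Let $\chi_R=\chi(\cdot/R)$ be a cut-off whose gradient is supported in $\mathcal C_R=\{R<|x|<2R\}$. On $\mathcal C_R$ the weight is comparable to a constant. If $\phi\in\cH$ is divergence free, Bogovskii's operator \cite[Section III.3]{Ga} gives $\phi_R\in H_0^2(\mathcal C_R)$ with $\dive\phi_R=\phi\cdot\na\chi_R$ and $\|\phi_R\|_{H^2}\ls\|\phi\|_{H^2(\mathcal C_R)}$, uniformly in $R\ge1$. Then $\chi_R\phi-\phi_R\to\phi$ in $\cH$, and it remains to mollify.

For the second assertion, let $q_R$ be the mean of $q$ on $\mathcal C_R$. Then $\int\chi_Rz\cdot\na q=-\int(q-q_R)z\cdot\na\chi_R$. This tends to zero by Poincar\'e's inequality on $\mathcal C_R$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGZ} H. Abidi, G. Gui and P. Zhang, Global refined Fujita-Kato solution of 3-D inhomogeneous incompressible Navier-Stokes equations with large density, arXiv:2410.09386.
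\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, {\it Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BP} J. Bourgain and N. Pavlovi\'c, Ill-posedness of the Navier-Stokes equations in a critical space in 3D, J. Funct. Anal. 255 (2008).
\bibitem{CMP} M. Cannone, Y. Meyer and F. Planchon, Solutions auto-similaires des \'equations de Navier-Stokes, S\'eminaire EDP, \'Ecole Polytechnique, 1993--1994.
\bibitem{CD} A. Carbonaro and O. Dragi\v cevi\'c, Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients, arXiv:1611.00653.
\bibitem{CM} A. Cialdea and V. Maz'ya, Criterion for the $L^p$-dissipativity of second order differential operators with complex coefficients, J. Math. Pures Appl. 84 (2005).
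\bibitem{D03} R. Danchin, Density-dependent incompressible viscous fluids in critical spaces, Proc. Roy. Soc. Edinburgh Sect. A 133 (2003).
\bibitem{D04} R. Danchin, Local and global well-posedness results for flows of inhomogeneous viscous fluids, Adv. Differential Equations 9 (2004).
\bibitem{DM} R. Danchin and P. B. Mucha, A Lagrangian approach for the incompressible Navier-Stokes equations with variable density, Comm. Pure Appl. Math. 65 (2012).
\bibitem{DW} R. Danchin and S. Wang, Global unique solutions for the inhomogeneous Navier-Stokes equations with only bounded density, in critical regularity spaces, arXiv:2201.11011.
\bibitem{DS} S. Daneri and L. Sz\'ekelyhidi, Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 224 (2017).
\bibitem{DP} M. Dindo\v s and J. Pipher, Regularity theory for solutions to second order elliptic operators with complex coefficients and the $L^p$ Dirichlet problem, arXiv:1612.01568.
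\bibitem{Fr} J. Frehse, An irregular complex valued solution to a scalar uniformly elliptic equation, Calc. Var. Partial Differential Equations 33 (2008).
\bibitem{FK} H. Fujita and T. Kato, On the Navier-Stokes initial value problem I, Arch. Ration. Mech. Anal. 16 (1964).
\bibitem{Ga} G. P. Galdi, {\it An Introduction to the Mathematical Theory of the Navier-Stokes Equations}, 2nd ed., Springer, 2011.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, {\it Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem{HSWZ} T. Hao, F. Shao, D. Wei and Z. Zhang, Global well-posedness of inhomogeneous Navier-Stokes equations with bounded density, arXiv:2406.19907.
\bibitem{HSWZZ} T. Hao, F. Shao, D. Wei, P. Zhang and Z. Zhang, Global well-posedness and self-similar solution of the inhomogeneous Navier-Stokes system, arXiv:2412.00390.
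\bibitem{Hoff} D. Hoff, Global solutions of the Navier-Stokes equations for multidimensional compressible flow with discontinuous initial data, J. Differential Equations 120 (1995).
\bibitem{HN} R. Hu, Q.-H. Nguyen, F. Shao, D. Wei, P. Zhang and Z. Zhang, Solutions of the 3D inhomogeneous incompressible Navier-Stokes system with initial velocity in $VMO^{-1}$, arXiv:2606.20207.
\bibitem{HPZ} J. Huang, M. Paicu and P. Zhang, Global well-posedness of incompressible inhomogeneous fluid systems with bounded density or non-Lipschitz velocity, Arch. Ration. Mech. Anal. 209 (2013).
\bibitem{Kato} T. Kato, Strong $L^p$-solutions of the Navier-Stokes equation in $\R^m$, with applications to weak solutions, Math. Z. 187 (1984).
\bibitem{Kim} H. Kim, A blow-up criterion for the nonhomogeneous incompressible Navier-Stokes equations, SIAM J. Math. Anal. 37 (2006).
\bibitem{KT} H. Koch and D. Tataru, Well-posedness for the Navier-Stokes equations, Adv. Math. 157 (2001).
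\bibitem{Lions} P.-L. Lions, {\it Mathematical Topics in Fluid Mechanics, Vol. 1}, Oxford University Press, 1996.
\bibitem{SP} E. S\'anchez-Palencia, {\it Non-Homogeneous Media and Vibration Theory}, Springer, 1980.
\bibitem{St} E. M. Stein, {\it Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{Xu} H. Xu, Maximal $L^1$ regularity for solutions to inhomogeneous incompressible Navier-Stokes equations, arXiv:2103.11513.
\bibitem{Z} P. Zhang, Global Fujita-Kato solution of 3-D inhomogeneous incompressible Navier-Stokes system, Adv. Math. 363 (2020); arXiv:1806.03612.
\end{thebibliography}

\end{document}
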